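\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\begin{abstract}
For every $\alpha<\frac13$ we construct stationary $C^\alpha$ solutions of the 3D incompressible Euler equations which violate the energy balance. The exponent $\frac13$ is optimal.
\end{abstract}

\title{Dissipative stationary Euler flows}
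\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\T^3=\R^3/(2\pi\Z)^3$ and let $f:\T^3\to\R^3$ be a smooth force with zero average. We consider distributional solutions of the stationary Euler equations
\begin{equation}\label{e:Euler}
\left\{\begin{array}{l}
\dv(v\otimes v)+\nabla p=f\\[1ex]
\dv v=0
\end{array}\right.
\end{equation}
and write $B=\frac12|v|^2+p$ for the Bernoulli function. Our main result is the following.

\begin{theorem}\label{t:main}
Let $0<\alpha<\frac13$.
\begin{itemize}
\item[(a)] There is a solution $v,p\in C^\alpha(\T^3)$ of \eqref{e:Euler} with $f=0$ such that $\dv(Bv)\neq0$.
\item[(b)] If $f$ is not a gradient and $D$ is any real number, there is a solution $v,p\in C^\alpha(\T^3)$ of \eqref{e:Euler} such that $v$ has zero average and
\[
\int_{\T^3}f\cdot v\,dx=D .
\]
\end{itemize}
\end{theorem}

When $D>0$, the force in (b) does positive work on a fluid which has no viscosity and whose state never changes. This cannot happen for $\alpha>\frac13$. To see why, mollify a $C^\alpha$ solution at scale $\ell$ and set $R_\ell=v_\ell\otimes v_\ell-(v\otimes v)_\ell$. Multiplying the mollified equation by $v_\ell$ gives
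\[
\dv\left(\left(\tfrac12|v_\ell|^2+p_\ell\right)v_\ell-R_\ell v_\ell\right)=f_\ell\cdot v_\ell-R_\ell:\nabla v_\ell .
\]
Since $|R_\ell|\le C\ell^{2\alpha}$ and $|\nabla v_\ell|\le C\ell^{\alpha-1}$, for $\alpha>\frac13$ we obtain in the limit
\begin{equation}\label{e:balance}
\dv(Bv)=f\cdot v\qquad\text{and hence}\qquad\int_{\T^3}f\cdot v\,dx=0 .
\end{equation}
This is the argument of Constantin, E and Titi \cite{CET}, in the local form of \cite{DR}. Theorem \ref{t:main} shows that $\frac13$ is the threshold for both identities in \eqref{e:balance}.

\begin{remark}
For $f=0$, \eqref{e:Euler} is also the system of magnetohydrostatics, with magnetic field $v$ and plasma pressure $-B$. Thus the pressure of a $C^\alpha$ equilibrium is a first integral of the field, in the weak sense, if $\alpha>\frac13$, and need not be one if $\alpha<\frac13$.
\end{remark}

\subsection{Onsager's conjecture for stationary flows}
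Onsager \cite{On} predicted that $\frac13$ is the critical H\"older exponent for the conservation of energy in the time-dependent Euler equations. Conservation above $\frac13$ was established in \cite{Ey,CET}. The first continuous dissipative solutions are due to De Lellis and Sz\'ekelyhidi \cite{DS}, who removed the Reynolds stress of an approximate solution by adding fast oscillations and iterated this operation. The exponent was raised to every value below $\frac15$ in \cite{I1,BDIS}, and to every value below $\frac13$ by Isett \cite{I2}; see also \cite{BDSV}. Giri and Radu \cite{GR} settled the two-dimensional case, and Mao and Qu \cite{MQ} have recently treated compressible flows.

All these solutions depend on time. The stationary version of the question asks whether \eqref{e:balance} can fail for every $\alpha<\frac13$. A stationary flow with anomalous energy flux was sought among homogeneous solutions by Luo and Shvydkoy \cite{LS} and by Shvydkoy \cite{Sh}, who found that the flux vanishes in the classes they considered. To our knowledge, the question was open in the H\"older scale.

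\subsection{$h$-principle}
Choffrut and Sz\'ekelyhidi \cite{CS} proved an $h$-principle for bounded, discontinuous solutions of the stationary Euler equations. The result closest to ours is that of Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. They construct stationary solutions in $C^\alpha(\T^3)$ for some $\alpha>0$, and they also prescribe the topology of the streamlines, which we do not attempt. Stationary convex integration at much lower regularity has been developed for the Navier--Stokes equations, see for instance \cite{Luo,CH,Zh}.

Part (b) of Theorem \ref{t:main} is a special case of the next statement. It says that below the Onsager exponent the equations impose no restriction on any finite set of linear observations of a divergence-free field.

\begin{theorem}\label{t:modes}
Let $0<\alpha<\frac13$, let $v_0$ be a smooth divergence-free field and let $\VV$ be a finite-dimensional space of smooth divergence-free fields. For every smooth $f$ with zero average there is a solution $v,p\in C^\alpha(\T^3)$ of \eqref{e:Euler} such that $v-v_0$ is $L^2$-orthogonal to $\VV$.
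\end{theorem}

\subsection{Comments on the proof}
The proof is an iteration of the type introduced in \cite{DS}, carried out near a velocity field without zeros.

{\bf 1)}\, In a stationary problem the fast phases must be constant along streamlines. This replaces the transported phases of \cite{I1,BDIS}. Since a phase must also be constant in the direction of the wave itself, in three dimensions we are left with plane waves. In particular the Mikado flows of \cite{DaS}, on which \cite{I2} relies, are not available. Nor is there a Cauchy problem whose exact solutions could be glued.

{\bf 2)}\, Plane waves with different directions interact strongly. Giri and Radu \cite{GR}, building on the temporal correctors of \cite{CL}, separate the directions in time by solving the linearized Euler equations. We borrow this strategy from them, together with the size of the intermediate scale. Here the directions are separated in space: each wave lives in its own thin slot, transversal to the flow.

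{\bf 3)}\, The new ingredient is the way in which the stress is moved into the slots. The linearized stationary equations are not of evolution type, and the pressure is nonlocal along the streamlines as well as across them. We therefore do not solve them on the slots or between them. We integrate the stress along streamlines and apply the Leray projection to the divergence of the resulting potential. The error is a smaller stress, about whose support we need to know nothing, and we remove it by a finite Neumann series. No estimate for the derivative of the stress along the flow is needed. Commuting the flow with a potential, rather than with the velocity, is an idea from the gluing estimates of \cite{I2,BDSV}.

{\bf 4)}\, We make no claim on the sign of the distribution $\dv(Bv)-f\cdot v$, nor on the endpoint $\alpha=\frac13$. The solutions in Theorem \ref{t:modes} are in general much larger than $v_0$.

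\section{Setup and plan of the paper}

We write $[u]_j$ for the maximum of the supremum norms of the derivatives of $u$ of order $j$. The operator $\Delta^{-1}$ annihilates constants and produces functions with zero average. Following \cite{DS}, we invert the divergence by symmetric matrix fields: for a vector field $u$ set
\begin{equation}\label{e:RR}
\RR u:=\nabla\Delta^{-1}u+(\nabla\Delta^{-1}u)^T-(\dv\Delta^{-1}u)\,\Id .
\end{equation}
Then $\dv\RR u=u$ whenever $u$ has zero average. Given $\VV$ as in Theorem \ref{t:modes}, we denote by $\Pi$ the $L^2$-orthogonal projection onto $\VV$.

\begin{definition}
A smooth vector field $v$ and a smooth symmetric matrix field $R$ on $\T^3$ solve the \emph{stationary Euler--Reynolds system} with force $f$ if, for some smooth $p$,
\begin{equation}\label{e:ER}
\dv(v\otimes v)+\nabla p=f+\dv R,\qquad \dv v=0 .
\end{equation}
\end{definition}

Both theorems are consequences of the following proposition.

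\begin{proposition}\label{p:iterate}
Let $\alpha$ and $\VV$ be as in Theorem \ref{t:modes}. There are $\beta\in(\alpha,\frac13)$, $\gamma\in(0,\frac23)$, $b>1$, $L\in\N$ and $\lambda_*>1$ for which the following holds.

Let $\lambda\ge\lambda_*$ and let $(v,R)$ solve \eqref{e:ER}, with any force $f$. Assume that $\frac14\le|v|\le4$ and
\begin{equation}\label{e:hyp}
[v]_j\le\lambda^{j-\beta}\quad(1\le j\le L),\qquad [R]_j\le\lambda^{j-\gamma}\quad(0\le j\le L).
\end{equation}
Then there is a solution $(v_1,R_1)$ of \eqref{e:ER}, with the same force, which satisfies \eqref{e:hyp} with $\lambda_1:=\lambda^b$ in place of $\lambda$, and
\begin{equation}\label{e:incr}
\Pi(v_1-v)=0,\qquad [v_1-v]_j\le\lambda_1^{j-\beta}\quad(j=0,1).
\end{equation}
\end{proposition}

\begin{corollary}\label{c:exact}
For large $N\in\N$, let $(v^N,R^N)$ solve \eqref{e:ER} with force $f^N$. Assume that $\frac12\le|v^N|\le2$ and that
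\begin{equation}\label{e:seq}
[v^N]_j\le C_jN^j,\qquad[R^N]_j\le C_jN^{j-1}\qquad\text{for all }j\ge0,
\end{equation}
with $C_j$ independent of $N$. Then for large $N$ there are solutions $u^N,p^N\in C^\alpha$ of \eqref{e:Euler} with force $f^N$ such that $\Pi(u^N-v^N)=0$ and $[u^N-v^N]_0\to0$.
\end{corollary}

\begin{proof}
Since $\gamma<\frac23<1-\beta$, we can choose $\vartheta$ with $\frac1{1-\beta}<\vartheta<\frac1\gamma$. For large $N$, \eqref{e:seq} implies \eqref{e:hyp} with $\lambda=N^\vartheta$. Set $\lambda_q=N^{\vartheta b^q}$. The sum $\sum_q\lambda_q^{-\beta}$ tends to $0$ as $N\to\infty$. Once it is less than $\frac14$, the bounds $\frac14\le|v|\le4$ persist and Proposition \ref{p:iterate} can be applied indefinitely.

We obtain pairs $(v_q,R_q)$ with $R_q\to0$ uniformly and, by interpolation, $\|v_{q+1}-v_q\|_{C^\alpha}\le C\lambda_{q+1}^{\alpha-\beta}$. Hence $v_q$ converges in $C^\alpha$ to a divergence-free field $u^N$. This field has the two stated properties, and $\dv(u^N\otimes u^N)-f^N$ is a gradient. The pressure
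\begin{equation}\label{e:pressure}
p^N=\Delta^{-1}\left(\dv f^N-\dv\dv(u^N\otimes u^N)\right)
\end{equation}
belongs to $C^\alpha$ by the Schauder estimates.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:modes}]
The field $W^N=(\sin Nx_3,\cos Nx_3,0)$ is divergence-free, has unit length and satisfies $\dv(W^N\otimes W^N)=0$. Moreover, every $C^j$ norm of $\Pi W^N$ decays faster than any power of $N$. Therefore
\[
v^N=W^N-\Pi W^N+N^{-1}v_0,\qquad R^N=v^N\otimes v^N-W^N\otimes W^N-N^{-2}\RR f
\]
satisfy the assumptions of Corollary \ref{c:exact} with $f^N=N^{-2}f$. For one large $N$ set $v=Nu^N$ and $p=N^2p^N$. This pair solves \eqref{e:Euler}, and $\Pi v=N\Pi v^N=\Pi v_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For (b), let $f_0=f-\nabla\Delta^{-1}\dv f\ne0$. Apply Theorem \ref{t:modes} with $\VV$ spanned by $f_0$ and the constant fields, and with $v_0=Df_0/\|f_0\|_{L^2}^2$.

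For (a), set
\begin{align*}
v^N&=e_3+\sin x_3\cos(Nx_1)\,e_2,\\
R^N&=N^{-1}\cos x_3\sin(Nx_1)\,(e_1\otimes e_2+e_2\otimes e_1).
\end{align*}
Then $\dv v^N=0$ and $\dv(v^N\otimes v^N)=\cos x_3\cos(Nx_1)\,e_2=\dv R^N$. So Corollary \ref{c:exact} applies with $f^N=0$. Since $\dv\dv(v^N\otimes v^N)=0$, \eqref{e:pressure} shows that $p^N\to0$ in $L^2$. Consequently, for $\varphi=\sin2x_3$,
\[
\int_{\T^3}\left(\tfrac12|u^N|^2+p^N\right)u^N\cdot\nabla\varphi\,dx\ \longrightarrow\ \int_{\T^3}\left(\tfrac12+\tfrac14\sin^2x_3\right)2\cos2x_3\,dx=-\pi^3 .
\]
Any sufficiently large $N$ gives the desired solution.
\end{proof}

\subsection{The parameters}
It remains to prove Proposition \ref{p:iterate}. Fix $\beta\in(\alpha,\frac13)$ and put
\[
\gamma:=2\beta+\left(\beta+\tfrac13\right)(b-1),
\]
where $b>1$ is so close to $1$ that $b-1\le\gamma<\frac23$. Note that
\begin{equation}\label{e:gamma}
\gamma>2\beta b .
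\end{equation}
Next choose $\varepsilon>0$ and $L,K\in\N$ with
\begin{equation}\label{e:eps}
\varepsilon<(b-1)\min\left\{\tfrac12\left(\tfrac13-\beta\right),\,1-\tfrac32\gamma\right\},\qquad \varepsilon L\ge2,\qquad\varepsilon K\ge3 .
\end{equation}
We define
\[
\delta=\lambda^{-\gamma},\quad\kappa=\lambda^{1+\varepsilon},\quad\Lambda=\frac{\lambda_1}{\kappa},\quad\mu=\delta^{1/2}\kappa\Lambda^{1/3},\quad\tau=\frac1\mu,\quad\rho=\frac{\lambda^{1-\beta}}{\mu}.
\]
Here $\delta$ and $\kappa$ are the size and the frequency of the stress, $\tau$ is the size of the flow boxes, and $\rho$ measures the variation of the velocity in one box. Explicitly, $\Lambda=\lambda^{b-1-\varepsilon}$ and $\rho=\lambda^{-\frac12(\frac13-\beta)(b-1)-\frac23\varepsilon}$. Our choices give
\begin{equation}\label{e:relations}
\rho\le\lambda^{-\varepsilon},\qquad \Lambda^{2/3}\le\mu\le\kappa\le\lambda_1,\qquad\lambda^{-2}\le\delta\Lambda^{-2/3}.
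\end{equation}
Indeed, $\mu\le\kappa$ follows from $b-1\le\gamma$, and $\mu\ge\lambda^{1-\beta}\ge\Lambda^{2/3}$ because $\Lambda\le\lambda$. We will use repeatedly the identities
\begin{equation}\label{e:identities}
\tau\kappa\delta=\delta^{1/2}\Lambda^{-1/3},\qquad \frac{\mu\delta^{1/2}}{\lambda_1}=\delta\Lambda^{-2/3}.
\end{equation}

For a smooth function $u$ we write
\begin{align*}
u&=O(A)&&\text{if }[u]_j\le C_jA\kappa^j\text{ for every }j\ge0,\\
u&=O_1(A)&&\text{if }[u]_j\le C_jA\lambda_1^j\text{ for every }j\ge0 .
\end{align*}
All constants may depend on $\VV$ and on the exponents just fixed. They do not depend on $\lambda$, on $(v,R,f)$, or on the indices $n,k$ introduced below. If an assumption of a lemma is of the form $u=O(A)$, the constants in its conclusion may also depend on those in the assumption. Both notations are compatible with products, and $O(A)$ implies $O_1(A)$. Finally, $\lambda$ is always assumed to be sufficiently large.

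\subsection{Construction of $v_1$}
Fix $\phi\in C_c^\infty(\R^3)$, even and equal to $1$ near the origin. Let $\bar v$ and $\bar R$ be obtained from $v$ and $R$ by the Fourier multiplier $\phi(\cdot/\kappa)$. By \eqref{e:hyp},
\begin{equation}\label{e:moll}
\bar v=O(1),\qquad\nabla\bar v=O(\rho\mu),\qquad\bar R=O(\delta),
\end{equation}
and, for $0\le j\le L$,
\begin{equation}\label{e:mollerr}
[v-\bar v]_j+[R-\bar R]_j\le C\kappa^{j-L}\lambda^L\le C\lambda^{-2}\kappa^j .
\end{equation}
In particular $|\bar v|\ge\frac15$. The pair $(\bar v,\bar R+R_{\rm mol})$ solves \eqref{e:ER}, where
\begin{equation}\label{e:Rmol}
R_{\rm mol}:=R-\bar R+\bar v\otimes\bar v-v\otimes v,\qquad [R_{\rm mol}]_j\le C\lambda^{-2}\kappa^j\quad(0\le j\le L).
\end{equation}
Up to a small element of $\VV$, the new velocity will be
\[
v_*=\bar v+w_s+w_o+w_c .
\]
The correction $w_s$ moves the stress into disjoint slots, the oscillation $w_o$ cancels it there, and $w_c$ restores incompressibility. The slots are constructed in Section \ref{s:geometry} and the maps are defined in Section \ref{s:maps}. Section \ref{s:singular} contains two standard analytic tools. The estimates occupy Sections \ref{s:velocity} and \ref{s:stress} and are collected in Section \ref{s:conclusion}.

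\section{Geometric preliminaries}\label{s:geometry}

\subsection{Flow boxes}
Let $\{x_n\}$ be a maximal $\tau$-separated subset of $\T^3$, and let $B_n$ be the open ball of radius $10\tau$ centered at $x_n$. Every point of $\T^3$ lies within distance $\tau$ of some $x_n$, and each $B_n$ meets at most $N_0$ of these balls, for an absolute constant $N_0$. Thus a sum over $n$ of terms which are $O(A)$ and supported in $B_n$ is again $O(A)$.

We identify the ball of radius $20\tau$ around $x_n$ with a ball in $\R^3$ and set
\[
d_n=\frac{\bar v(x_n)}{|\bar v(x_n)|},\qquad s=(x-x_n)\cdot d_n,\qquad x'=x-x_n-sd_n,\qquad\sigma_n=\bar v\cdot d_n .
\]
On this ball $|\bar v-\bar v(x_n)|\le C\rho$, and so $\sigma_n\ge\frac16$. Fix $\zeta\in C_c^\infty((-2,2))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-1,1]$, and let $\theta_n=\zeta(|x-x_n|/10\tau)$. On the slab $\Sigma_n=\{|s|\le5\tau\}\subset\R^3$ we define
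\begin{equation}\label{e:U}
U_n:=d_n+\theta_n\left(\frac{\bar v}{\sigma_n}-d_n\right).
\end{equation}
The term in parentheses vanishes at $x_n$ and its gradient is $O(\rho\mu)$. Since $\mu\le\kappa$, we get
\begin{equation}\label{e:Uest}
U_n\cdot d_n=1,\quad U_n-d_n=O(\rho),\quad\nabla U_n=O(\rho\mu),\quad\bar v=\sigma_nU_n\ \text{ in }B_n\cap\Sigma_n .
\end{equation}
The coordinate $s$ therefore plays the role of time for the flow of $U_n$.

\begin{lemma}[Transport across a box]\label{l:transport}
Let $V=O(1)$ be a vector field on $\Sigma_n$ with $V\cdot d_n=1$ and $\nabla V=O(\mu)$. Let $|s_0|\le5\tau$, and let the possibly vector-valued function $u$ solve
\[
V\cdot\nabla u=\Gamma u+F\ \text{ in }\Sigma_n,\qquad u=u_0\ \text{ on }\{s=s_0\},
\]
where $\Gamma=O(\mu)$, $F=O(\mu A)$ and $u_0=O(A)$. Then $u=O(A)$.
\end{lemma}

\begin{proof}
Write $V=d_n+V'$ and let $\nabla'$ be the gradient in $x'$. Differentiating $j$ times in $x'$ gives
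\[
|V\cdot\nabla(\nabla'^{\,j}u)|\le C\mu|\nabla'^{\,j}u|+C\mu\sum_{i<j}\kappa^{j-i}|\nabla'^{\,i}u|+C\mu A\kappa^j .
\]
The integral curves of $V$ cross $\Sigma_n$ in time $10/\mu$. Gronwall's inequality and induction on $j$ yield $|\nabla'^{\,j}u|\le C_jA\kappa^j$. The derivatives involving $s$ are then estimated inductively from $\partial_su=-V'\cdot\nabla'u+\Gamma u+F$, using $\mu\le\kappa$.
\end{proof}

We label the streamlines by the map $Y_n:\Sigma_n\to d_n^\perp$ which solves
\begin{equation}\label{e:Y}
U_n\cdot\nabla Y_n=0,\qquad Y_n=x'\ \text{ on }\{s=0\}.
\end{equation}
It satisfies
\begin{equation}\label{e:Yest}
|Y_n-x'|\le C\rho\tau,\qquad\nabla Y_n-\nabla x'=O(\rho).
\end{equation}
The first bound follows from $|U_n-d_n|\le C\rho$. For the second, note that $U_n\cdot\nabla\partial_iY_n=-\partial_iU_n\cdot\nabla Y_n$, and that on $\{s=0\}$ we have $\nabla'Y_n=\nabla'x'$ and $\partial_sY_n=d_n-U_n$. So Lemma \ref{l:transport} applies to $u=\nabla Y_n-\nabla x'$ with $A=\rho$. In particular the tube $\{x\in\Sigma_n:|Y_n|\le4\tau\}$ is contained in $B_n$.

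\subsection{Slots}
Each box will contain six thin slots transversal to the flow.

\begin{lemma}[Disjoint slots]\label{l:slots}
Let $Q=18N_0+1$. For all $n$ and all $k\in\{1,\dots,6\}$ one can choose $s_{n,k}\in\{3\tau+j\tau/Q:0\le j<Q\}$ so that the sets
\[
P_{n,k}:=\{x\in B_n:\ s_{n,k}<s<s_{n,k}+\tau/Q\}
\]
are pairwise disjoint.
\end{lemma}

\begin{proof}
We choose the slots one at a time. Suppose that $P_{m,l}$ has been chosen and meets $B_n$. Then $|d_m-d_n|\le C\rho$. Hence on $B_m\cap B_n$ the longitudinal coordinates of the two boxes differ by a constant, up to an error of size $C\rho\tau$. The values of $s=(x-x_n)\cdot d_n$ on $P_{m,l}\cap B_n$ thus lie in an interval of length less than $2\tau/Q$. This excludes at most three values of $s_{n,k}$. At most $6N_0$ slots meet $B_n$, so one of the $Q$ values is still available.
\end{proof}

\subsection{The geometric lemma}
Let $\xi_1,\dots,\xi_6$ be the unit vectors $(e_i\pm e_j)/\sqrt2$, $i<j$. The matrices $\xi_k\otimes\xi_k$ form a basis of the symmetric matrices, and $\Id=\frac12\sum_k\xi_k\otimes\xi_k$. We denote by $S^k$ the coordinates of a symmetric matrix $S$ in this basis. The next lemma states that, up to a derivative along the flow, every stress is concentrated in the slots and has rank at most one in each of them.

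\begin{lemma}[Geometric Lemma]\label{l:geom}
To every smooth symmetric matrix field $S$ one can associate, linearly, a smooth symmetric matrix field $y[S]$ and smooth functions $r_{n,k}[S]$, compactly supported in $P_{n,k}$, with the following properties.
\begin{itemize}
\item[(a)] $\displaystyle\bar v\cdot\nabla y[S]=S-\sum_{n,k}r_{n,k}[S]\,\xi_k\otimes\xi_k$.
\item[(b)] If $S=O(A)$, then $y[S]=O(\tau A)$ and $r_{n,k}[S]=O(A)$.
\item[(c)] If $S=O(\delta)$ and $S^k\ge\delta$ for all $k$, then $r_{n,k}[S]=a_{n,k}^2$, where $a_{n,k}$ is smooth and
\[
a_{n,k}=O(\delta^{1/2}),\qquad\bar v\cdot\nabla a_{n,k}=O(\mu\delta^{1/2}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1.} On $\Sigma_n$ let $\chi_n=\zeta(2|Y_n|/3\tau)$ and $h_n=\zeta(s/\tau)$. Both are $O(1)$, and $U_n\cdot\nabla\chi_n=0$. The product $\chi_n^2h_n$ is compactly supported in $B_n$ and equals $1$ where $|x-x_n|\le\tau$. Hence
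\[
\Psi:=\sum_n\chi_n^2h_n
\]
is a smooth function on $\T^3$ with $\Psi\ge1$ and $\Psi=O(1)$.

Fix $g\in C_c^\infty((0,1/Q))$ with $\int g^2=1$ and set
\[
g_{n,k}=g\left(\frac{s-s_{n,k}}{\tau}\right),\qquad G_{n,k}=\frac1\tau\int_{-5\tau}^sg_{n,k}^2\,ds' .
\]
Both are $O(1)$. Moreover $G_{n,k}=0$ for $s\le3\tau$ and $G_{n,k}=1$ for $s\ge4\tau$.

\smallskip
{\bf Step 2.} Define $H_{n,k}$ and $J_{n,k}$ on $\Sigma_n$ by
\begin{align*}
U_n\cdot\nabla H_{n,k}&=\frac{\theta_nh_nS^k}{\sigma_n\Psi},&H_{n,k}&=0\ \text{ on }\{s=-2\tau\},\\
U_n\cdot\nabla J_{n,k}&=0,&J_{n,k}&=H_{n,k}\ \text{ on }\{s=2\tau\}.
\end{align*}
Then $H_{n,k}=0$ for $s\le-2\tau$ and $H_{n,k}=J_{n,k}$ for $s\ge2\tau$. Therefore
\[
y_{n,k}:=\chi_n^2\,(H_{n,k}-G_{n,k}J_{n,k})
\]
is supported in $\{|Y_n|\le3\tau,\ -2\tau\le s\le4\tau\}\subset B_n$, and we regard it as a function on $\T^3$. By \eqref{e:Uest},
\[
\bar v\cdot\nabla y_{n,k}=\frac{\chi_n^2h_n}{\Psi}S^k-r_{n,k},\qquad\text{where}\quad r_{n,k}:=\chi_n^2\,g_{n,k}^2\,\frac{\sigma_nJ_{n,k}}{\tau}.
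\]
With $y[S]:=\sum_{n,k}y_{n,k}\,\xi_k\otimes\xi_k$ we obtain (a). If $S=O(A)$, Lemma \ref{l:transport} gives $H_{n,k},J_{n,k}=O(\tau A)$, and (b) follows.

\smallskip
{\bf Step 3.} Assume the hypotheses of (c). The value of $J_{n,k}$ is the integral of $\theta_nh_nS^k/(\sigma_n\Psi)$ along an integral curve of $U_n$. On the tube $\{|Y_n|\le4\tau\}$ we have $\theta_n=1$, and hence $J_{n,k}\ge c\tau\delta$ for a constant $c>0$. Thus $(J_{n,k}/\tau)^{1/2}=O(\delta^{1/2})$ there, and
\[
a_{n,k}:=\chi_n\,g_{n,k}\,\sigma_n^{1/2}\,(J_{n,k}/\tau)^{1/2}
\]
is smooth and $O(\delta^{1/2})$. The factors $\chi_n$ and $J_{n,k}$ are constant along the flow, while $\nabla g_{n,k}=O(\mu)$ and $\nabla\sigma_n=O(\rho\mu)$. This proves the last estimate.
\end{proof}

\section{The maps $v_1$ and $R_1$}\label{s:maps}

\subsection{The correction $w_s$}\label{ss:ws}
For a symmetric matrix field $y$ let
\[
q[y]:=\Delta^{-1}\dv\dv y,\qquad u[y]:=\dv y-\nabla q[y].
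\]
Thus $u[y]$ is the Leray projection of $\dv y$. Define also, with summation over repeated indices,
\[
z_{ij}[y]:=\Delta^{-1}(\partial_j\partial_ly_{il}-\partial_i\partial_ly_{jl}),\qquad T_{il}[y]:=-y_{ij}\partial_j\bar v_l+q\,\partial_i\bar v_l+z_{jl}\partial_j\bar v_i .
\]
The point of the next identity is that $T$ contains $\bar v$ only through its gradient, and $y$ only through operators of order zero.

\begin{lemma}[The linearized equation]\label{l:linear}
With $u=u[y]$, $q=q[y]$ and $T=T[y]$,
\[
\dv(\bar v\otimes u+u\otimes\bar v)+\nabla(\bar v\cdot\nabla q)=\dv(\bar v\cdot\nabla y)+\dv T .
\]
\end{lemma}

\begin{proof}
Since $\dv\bar v=0$,
\begin{align*}
\bar v\cdot\nabla(\partial_jy_{ij})&=\partial_j(\bar v\cdot\nabla y_{ij})-\partial_l(y_{ij}\partial_j\bar v_l),\\
\bar v\cdot\nabla(\partial_iq)&=\partial_i(\bar v\cdot\nabla q)-\partial_l(q\,\partial_i\bar v_l).
\end{align*}
Moreover $z$ is antisymmetric and $\partial_lz_{jl}=u_j$, so that $u_j\partial_j\bar v_i=\partial_l(z_{jl}\partial_j\bar v_i)$. Subtract the second identity from the first and add the third.
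\end{proof}

For each $n,k$ choose a unit vector $\nu_{n,k}$ orthogonal to both $d_n$ and $\xi_k$. This is where three dimensions are needed. Set
\[
\eta_{n,k}:=\xi_k\times\nu_{n,k},\qquad\bar\xi_{n,k}:=\nabla(\nu_{n,k}\cdot Y_n)\times\eta_{n,k}.
\]
Since $\nu_{n,k}\times\eta_{n,k}=\xi_k$, \eqref{e:Yest} gives
\begin{equation}\label{e:xibar}
\nabla(\nu_{n,k}\cdot Y_n)=\nu_{n,k}+O(\rho),\qquad\bar\xi_{n,k}=\xi_k+O(\rho).
\end{equation}
We introduce a linear operator on symmetric matrix fields,
\[
\EE S:=\RR\dv T\big[y[S]\big]+\sum_{n,k}r_{n,k}[S]\left(\bar\xi_{n,k}\otimes\bar\xi_{n,k}-\xi_k\otimes\xi_k\right).
\]
By \eqref{e:moll} there is a constant $C_0$ such that $S_0:=C_0\delta\,\Id-\bar R$ has coordinates $S_0^k\ge2\delta$. We now define
\begin{equation}\label{e:S}
S:=\sum_{j=0}^{K-1}(-\EE)^jS_0,\qquad w_s:=u\big[y[S]\big],\qquad\tilde v:=\bar v+w_s .
\end{equation}
Observe that $S+\EE S=S_0-(-\EE)^KS_0$ and $\dv S_0=-\dv\bar R$. Lemmas \ref{l:geom}(a) and \ref{l:linear} therefore show that, up to a gradient,
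\begin{multline}\label{e:newton}
\dv(\bar v\otimes w_s+w_s\otimes\bar v)+\dv\sum_{n,k}r_{n,k}[S]\,\bar\xi_{n,k}\otimes\bar\xi_{n,k}\\
=-\dv\left(\bar R+(-\EE)^KS_0\right).
\end{multline}

\subsection{The perturbation $w_o$ and the correction $w_c$}
Lemma \ref{l:ws} below, which involves only the objects defined so far, shows that $S$ satisfies the assumptions of Lemma \ref{l:geom}(c) and that $w_s$ is uniformly small. Let $a_{n,k}$ be the resulting amplitudes. Define $\tilde U_n$ and $\tilde Y_n$ as in \eqref{e:U} and \eqref{e:Y}, with $\tilde v$ and $\tilde v\cdot d_n$ in place of $\bar v$ and $\sigma_n$, and set
\[
\Phi_{n,k}:=\nu_{n,k}\cdot\tilde Y_n,\qquad\tilde\xi_{n,k}:=\nabla\Phi_{n,k}\times\eta_{n,k}.
\]
In $P_{n,k}$ we then have
\begin{equation}\label{e:orth}
\tilde v\cdot\nabla\Phi_{n,k}=0,\qquad\tilde\xi_{n,k}\cdot\nabla\Phi_{n,k}=0 .
\end{equation}
From now on we omit the indices $n,k$ in sums over the slots. Let
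\begin{equation}\label{e:w}
w:=\frac{\sqrt2}{\lambda_1}\curl\sum a\sin(\lambda_1\Phi)\,\eta=w_o+w_c,
\end{equation}
where
\[
w_o:=\sqrt2\sum a\cos(\lambda_1\Phi)\,\tilde\xi,\qquad w_c:=\frac{\sqrt2}{\lambda_1}\sum\sin(\lambda_1\Phi)\,\nabla a\times\eta .
\]
The slots are disjoint, so different waves do not interact:
\begin{equation}\label{e:wowo}
w_o\otimes w_o=\sum a^2\,\tilde\xi\otimes\tilde\xi+\sum a^2\cos(2\lambda_1\Phi)\,\tilde\xi\otimes\tilde\xi .
\end{equation}

\subsection{The velocity $v_1$}
We set
\[
v_*:=\tilde v+w,\qquad v_1:=v_*-\Pi(v_*-v).
\]
Then $v_1$ is smooth and divergence-free, and $\Pi(v_1-v)=0$.

\subsection{The Reynolds stress $R_1$}
Define $R_1:=R_{\rm mol}+R_{\rm tr}+R_{\rm osc}+R_{\rm err}$, where $R_{\rm mol}$ is given by \eqref{e:Rmol} and
\begin{align*}
R_{\rm tr}&:=\RR\left(\tilde v\cdot\nabla w+w\cdot\nabla\tilde v\right),\\
R_{\rm osc}&:=\RR\dv\sum a^2\cos(2\lambda_1\Phi)\,\tilde\xi\otimes\tilde\xi,\\
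R_{\rm err}&:=-(-\EE)^KS_0+w_s\otimes w_s+\sum a^2\left(\tilde\xi\otimes\tilde\xi-\bar\xi\otimes\bar\xi\right)\\
&\qquad+(w\otimes w-w_o\otimes w_o)+(v_1\otimes v_1-v_*\otimes v_*).
\end{align*}
To check that $(v_1,R_1)$ solves \eqref{e:ER}, expand
\[
v_*\otimes v_*=\bar v\otimes\bar v+(\bar v\otimes w_s+w_s\otimes\bar v)+w_s\otimes w_s+(\tilde v\otimes w+w\otimes\tilde v)+w\otimes w
\]
and take the divergence. Up to a gradient, the first term gives $f+\dv(\bar R+R_{\rm mol})$. The second is given by \eqref{e:newton}, in which $r_{n,k}[S]=a_{n,k}^2$, and it cancels $\dv\bar R$. The fourth gives $\dv R_{\rm tr}$. Using \eqref{e:wowo} for the last term, we find that $\dv(v_1\otimes v_1)-f-\dv R_1$ is a gradient.

\section{Singular integrals and stationary phase}\label{s:singular}

By an \emph{operator of order zero} we mean a Fourier multiplier on $\T^3$ whose symbol is smooth and $0$-homogeneous away from the origin. The maps $y\mapsto q[y]$ and $y\mapsto z[y]$, the Leray projection and $\RR\dv$ are of this type.

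\begin{proposition}\label{p:CZ}
Let $\mathcal T$ be an operator of order zero. If $u=O(A)$, then $\mathcal Tu=O(A\log\lambda)$. The same holds with $O_1$ in place of $O$.
\end{proposition}

\begin{proof}
The Littlewood--Paley piece of $\mathcal Tu$ at frequency $2^i$ is bounded uniformly by $C\min\{[u]_0,2^{-i}[u]_1\}$. Summing over $i$ gives $[\mathcal Tu]_0\le C([u]_0\log\kappa+\kappa^{-1}[u]_1)$. Apply this to the derivatives of $u$. The argument with $\lambda_1$ in place of $\kappa$ is identical.
\end{proof}

The next estimate is the version for nonlinear phases of the one in \cite[Section 5]{DS}.

\begin{proposition}\label{p:phase}
Let $c_{n,k}=O(A)$ be complex vector fields compactly supported in $P_{n,k}$. Let $\varphi_{n,k}$ be real functions on $P_{n,k}$ with $\nabla\varphi_{n,k}=O(1)$ and $|\nabla\varphi_{n,k}|\ge\frac12$. Then
\[
\RR\Big(\sum c\,e^{i\lambda_1\varphi}\Big)=O_1\left(A\lambda_1^{-1}\log\lambda\right).
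\]
\end{proposition}

\begin{proof}
With $X=c\otimes\nabla\varphi/(i\lambda_1|\nabla\varphi|^2)=O(A/\lambda_1)$ we have
\[
c\,e^{i\lambda_1\varphi}=\dv\left(Xe^{i\lambda_1\varphi}\right)-(\dv X)\,e^{i\lambda_1\varphi},\qquad\dv X=O(A/\Lambda).
\]
Since $\Lambda$ is a fixed positive power of $\lambda$, there is an integer $m$, independent of $\lambda$, with $\Lambda^m\ge\lambda_1$. Repeating the computation $m$ times, and noting that $e^{i\lambda_1\varphi}=O_1(1)$, we write the sum as $\dv F_1+F_2$ with $F_1,F_2=O_1(A/\lambda_1)$. Proposition \ref{p:CZ} applies to $\RR\dv F_1$. As for $\RR F_2$, the operator $\RR$ is a convolution with an integrable kernel.
\end{proof}

\section{Estimates on the correctors and the velocity}\label{s:velocity}

\begin{lemma}[Estimate on the correction $w_s$]\label{l:ws}
The field $S$ of \eqref{e:S} satisfies $S=O(\delta)$ and $S^k\ge\delta$ for all $k$. Moreover
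\[
(-\EE)^KS_0=O(\lambda^{-2}),\qquad w_s=O\left(\delta^{1/2}\Lambda^{-1/3}\log\lambda\right),\qquad\nabla\tilde v=O(\mu).
\]
\end{lemma}

\begin{proof}
Let $S'=O(A)$ be a symmetric matrix field. Then $y[S']=O(\tau A)$ by Lemma \ref{l:geom}(b). Proposition \ref{p:CZ} and $\nabla\bar v=O(\rho\mu)$ give $T[y[S']]=O(\rho A\log\lambda)$. Applying Proposition \ref{p:CZ} once more, and using \eqref{e:xibar} for the second term of $\EE$, we get
\[
\EE S'=O\left(A\rho\log^2\lambda\right).
\]
Hence $(-\EE)^jS_0=O(\delta(\rho\log^2\lambda)^j)$ for $0\le j\le K$. Since $\rho\le\lambda^{-\varepsilon}$, $\varepsilon K\ge3$ and $S_0^k\ge2\delta$, this proves the claims on $S$ and on $(-\EE)^KS_0$.

Next, $\dv y[S]=O(\tau\kappa\delta)$, and the estimate on $w_s$ follows from \eqref{e:identities} and Proposition \ref{p:CZ}. Finally, $\nabla w_s=O(\mu\Lambda^{-2/3}\log\lambda)$, so that $\nabla\tilde v=O(\mu)$.
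\end{proof}

\begin{lemma}[Estimate on the phases]\label{l:phases}
In $P_{n,k}$ we have $\nabla\Phi_{n,k}=O(1)$, $|\nabla\Phi_{n,k}|\ge\frac12$, and
\begin{gather}
\tilde\xi_{n,k}-\bar\xi_{n,k}=O\left(\Lambda^{-2/3}\log\lambda\right),\label{e:xidiff}\\
\tilde v\cdot\nabla\tilde\xi_{n,k}=O(\mu),\qquad\tilde v\cdot\nabla a_{n,k}=O(\mu\delta^{1/2}).\label{e:material}
\end{gather}
\end{lemma}

\begin{proof}
Put $\omega=\delta^{1/2}\Lambda^{-1/3}\log\lambda$, so that $\kappa\omega=\mu\Lambda^{-2/3}\log\lambda\le\mu$. By Lemma \ref{l:ws}, $\tilde U_n-U_n=O(\omega)$, and therefore $\nabla\tilde U_n=O(\mu)$. The difference $Z=\tilde Y_n-Y_n$ vanishes on $\{s=0\}$ and solves
\[
\tilde U_n\cdot\nabla Z=(U_n-\tilde U_n)\cdot\nabla Y_n=O(\omega).
\]
Lemma \ref{l:transport} gives $Z=O(\tau\omega)$, whence $\nabla Z=O(\kappa\tau\omega)=O(\Lambda^{-2/3}\log\lambda)$. Together with \eqref{e:xibar}, this proves \eqref{e:xidiff} and the two claims on $\nabla\Phi_{n,k}$.

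Differentiating the first identity in \eqref{e:orth} yields $\tilde v\cdot\nabla\partial_i\Phi=-\partial_i\tilde v\cdot\nabla\Phi=O(\mu)$, which gives the first estimate in \eqref{e:material}. The second follows from Lemma \ref{l:geom}(c), because $w_s\cdot\nabla a=O(\kappa\omega\delta^{1/2})$.
\end{proof}

\begin{lemma}[Estimate on the velocity]\label{l:velocity}
We have
\[
w_o=O_1(\delta^{1/2}),\qquad w_c=O_1(\delta^{1/2}\Lambda^{-1}),\qquad v_1-v_*=O_1(\delta\Lambda^{-2/3}).
\]
\end{lemma}

\begin{proof}
The first two bounds follow from $a=O(\delta^{1/2})$ and $\nabla\Phi=O(1)$. For the third, let $\varphi$ belong to a fixed orthonormal basis of $\VV$. Since $\dv\varphi=0$, integration by parts gives
\[
\int\varphi\cdot w_s=-\int\nabla\varphi:y[S],\qquad\int\varphi\cdot w=\frac{\sqrt2}{\lambda_1}\int\curl\varphi\cdot\sum a\sin(\lambda_1\Phi)\,\eta .
\]
Combining this with \eqref{e:mollerr}, \eqref{e:relations} and \eqref{e:identities},
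\[
\left|\int\varphi\cdot(v_*-v)\right|\le C\left(\lambda^{-2}+\tau\delta+\frac{\delta^{1/2}}{\lambda_1}\right)\le C\delta\Lambda^{-2/3}.
\]
Hence $\Pi(v_*-v)$ is a combination of finitely many fixed smooth fields, with coefficients of this size.
\end{proof}

\section{Estimates on the Reynolds stress}\label{s:stress}

The term $R_{\rm mol}$ was estimated in \eqref{e:Rmol}. We treat the other three in turn.

\begin{lemma}[The transport part]\label{l:tr}
$R_{\rm tr}=O_1\left(\delta\Lambda^{-2/3}\log\lambda\right)$.
\end{lemma}

\begin{proof}
By \eqref{e:orth}, the derivative $\tilde v\cdot\nabla$ does not act on the fast factors in $w_o$ and $w_c$. Thus
\[
\tilde v\cdot\nabla w+w\cdot\nabla\tilde v=\sqrt2\sum\left(c\cos(\lambda_1\Phi)+c'\sin(\lambda_1\Phi)\right),
\]
where
\[
c=\tilde v\cdot\nabla(a\tilde\xi)+a\,\tilde\xi\cdot\nabla\tilde v,\qquad c'=\frac1{\lambda_1}\Big((\tilde v\cdot\nabla\nabla a)\times\eta+(\nabla a\times\eta)\cdot\nabla\tilde v\Big).
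\]
From \eqref{e:material} and $\nabla\tilde v=O(\mu)$ we get $c=O(\mu\delta^{1/2})$. Since $\tilde v\cdot\nabla\partial_ia=\partial_i(\tilde v\cdot\nabla a)-\partial_i\tilde v\cdot\nabla a$, we also get $c'=O(\mu\delta^{1/2}\Lambda^{-1})$. Now apply Proposition \ref{p:phase} with the phases $\pm\Phi$, and use the second identity in \eqref{e:identities}.
\end{proof}

\begin{lemma}[The oscillation part]\label{l:osc}
$R_{\rm osc}=O_1\left(\delta\Lambda^{-1}\log\lambda\right)$.
\end{lemma}

\begin{proof}
Because $\tilde\xi\cdot\nabla\Phi=0$,
\[
\dv\left(a^2\cos(2\lambda_1\Phi)\,\tilde\xi\otimes\tilde\xi\right)=\cos(2\lambda_1\Phi)\,\dv\left(a^2\,\tilde\xi\otimes\tilde\xi\right).
\]
The last factor is $O(\kappa\delta)$. The claim follows from Proposition \ref{p:phase} with the phases $\pm2\Phi$.
\end{proof}

\begin{lemma}[The error]\label{l:err}
$R_{\rm err}=O_1\left(\delta\Lambda^{-2/3}\log^2\lambda\right)$.
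\end{lemma}

\begin{proof}
By Lemma \ref{l:ws}, the first term of $R_{\rm err}$ is $O(\lambda^{-2})$ and the second is $O(\delta\Lambda^{-2/3}\log^2\lambda)$. The third is $O(\delta\Lambda^{-2/3}\log\lambda)$ by \eqref{e:xidiff}. By Lemma \ref{l:velocity}, the fourth is $O_1(\delta\Lambda^{-1})$ and, since $v_*=O_1(1)$, the fifth is $O_1(\delta\Lambda^{-2/3})$. It remains to recall that $\lambda^{-2}\le\delta\Lambda^{-2/3}$.
\end{proof}

\section{Conclusion: Proof of Proposition \ref{p:iterate}}\label{s:conclusion}

We saw in Section \ref{s:maps} that $(v_1,R_1)$ solves \eqref{e:ER} with force $f$, and that $\Pi(v_1-v)=0$. By \eqref{e:mollerr} and Lemmas \ref{l:ws} and \ref{l:velocity}, for $0\le j\le L$,
\[
[v_1-v]_j\le C\delta^{1/2}\lambda_1^j=C\lambda^{\beta b-\gamma/2}\,\lambda_1^{j-\beta}.
\]
The exponent $\beta b-\gamma/2$ is negative by \eqref{e:gamma}. So for large $\lambda$ the right-hand side is at most $\frac12\lambda_1^{j-\beta}$, which gives \eqref{e:incr}. For $1\le j\le L$ we also have $[v]_j\le\lambda^{j-\beta}\le\frac12\lambda_1^{j-\beta}$, and therefore $[v_1]_j\le\lambda_1^{j-\beta}$.

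Finally, \eqref{e:Rmol} and Lemmas \ref{l:tr}, \ref{l:osc} and \ref{l:err} give, for $0\le j\le L$,
\[
[R_1]_j\le C\delta\Lambda^{-2/3}(\log\lambda)^2\,\lambda_1^j=C(\log\lambda)^2\,\lambda^{\gamma(b-1)-\frac23(b-1-\varepsilon)}\,\lambda_1^{j-\gamma}.
\]
By \eqref{e:eps} we have $\gamma(b-1)<\frac23(b-1-\varepsilon)$. Hence $[R_1]_j\le\lambda_1^{j-\gamma}$ for large $\lambda$. All the largeness conditions on $\lambda$ depend only on $\VV$ and on the fixed exponents, and they determine $\lambda_*$. The proposition is proved. \qed

\end{document}
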